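\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{subsection}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem*{question}{Question}
\newtheorem{definition}[equation]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\rb}{\overline{r}}
\newcommand{\rhob}{\overline{\rho}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
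\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\title{Change of weight without self-duality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $F$ be a CM field and let $\rb$ be the mod~$p$ Galois representation of a potentially diagonalisable, regular algebraic cusp form on $\GL_n$ over $F$, not assumed self-dual. Under global hypotheses on $F$ and on the image of $\rb$, we prove that $\rb$ occurs in the cohomology of $\GL_n$ in every weight in which it has potentially diagonalisable crystalline lifts above $p$. No genericity or semisimplicity is required of the local representations, and $p$ may be ramified in $F$. The classes produced are in general torsion. We find them in the boundary of a Shimura variety for $U(n,n)$, by showing that its patched cohomology cannot be Cohen--Macaulay at a general reducible point.
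\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be an imaginary CM field with maximal totally real subfield $F^+$. Put $d=[F^+:\Q]$, let $n\geq 2$, and let $p>n$ be a prime. A weight is a tuple $\lambda=(\lambda_\tau)$ of dominant weights of $\GL_n$, indexed by the embeddings $\tau\colon F\to\overline{\Q}_p$. It gives a local system of lattices $V_\lambda$ on the locally symmetric spaces $X_K$ of $\GL_n$ over $F$. We call an irreducible $\rb\colon G_F\to\GL_n(\overline{\F}_p)$ \emph{automorphic of weight $\lambda$} if
$$
H^*(X_K,V_\lambda)_{\m}\neq 0
$$
for some neat level $K$ which is hyperspecial at $p$, where $\m$ is the maximal ideal of the Hecke algebra determined by $\rb$. A crystalline representation has weight $\lambda$ if its $\tau$-Hodge--Tate weights are the integers $\lambda_{\tau,j}+n-j$.

One form of the weight part of Serre's conjecture predicts that an automorphic $\rb$ is automorphic of weight $\lambda$ exactly when it has crystalline lifts of weight $\lambda$ at all $v\mid p$, cf.~\cite{GHS}. Necessity is a matter of local--global compatibility, for which see \cite{CN,AHTW}. For sufficiency the basic tool is the change of weight theorem of Barnet-Lamb, Gee, Geraghty and Taylor \cite{BLGGT,BLGG}: if $\rb$ comes from a potentially diagonalisable \emph{conjugate self-dual} cusp form, then potentially diagonalisable local lifts are enough. This is what led Bartlett \cite{Bar} to ask when a crystalline lift can be replaced by a potentially diagonalisable one of the same weight.

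The proof of that theorem constructs a global lift of weight $\lambda$ in characteristic zero. Without self-duality the deformation ring of such lifts has expected dimension $2-dn$, and for most $\lambda$ purity forces $H^*(X_K,V_\lambda)_\m$ to be torsion. So a global question has to be answered before local lifting results can be applied to a general $\rb$.

\begin{question}
Suppose $\rb$ is automorphic, but not conjugate self-dual. Do potentially diagonalisable crystalline lifts of weight $\lambda$ still make $\rb$ automorphic of weight $\lambda$?
\end{question}

The closest earlier result is due to Le and Le Hung \cite{LL}, who point out that arguments by potential diagonalisability are unavailable in this setting. Using local models instead, they determine the Serre weights of the reduction of a suitable weight zero cusp form when $p$ splits completely in $F$ and each $\rb|_{G_{F_v}}$ is tame and satisfies an inexplicit genericity condition. Here we answer the question with no condition on the shape of the $\rb|_{G_{F_v}}$ or on the ramification of $p$.

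\begin{theoremA}\label{thmA}
Suppose that $p$ splits in an imaginary quadratic subfield of $F$, and that $d$ is even or $d\geq n+2$. Let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n(\mathbb{A}_F)$, unramified above $p$. Suppose its Galois representation $r_\pi$ is crystalline and potentially diagonalisable at each $v\mid p$, and that the reduction $\rb$ has large image (Definition~\ref{large}).

If $\rb|_{G_{F_v}}$ has a potentially diagonalisable crystalline lift of weight $\lambda$ for every $v\mid p$, then $\rb$ is automorphic of weight $\lambda$.
\end{theoremA}

For example, the image is large if it lies between $\SL_n(\F_q)$ and $\overline{\F}_p^\times\GL_n(\F_q)$, and $p$ is unramified in $F$ and large in terms of $n$. Every positive answer to Bartlett's question now has a consequence for torsion classes.

\begin{theoremA}\label{thmB}
Let $F$ and $\rb$ be as in Theorem~\ref{thmA}. Suppose that for each $v\mid p$ there is a crystalline lift of $\rb|_{G_{F_v}}$ of weight $\lambda$, and that one of the following holds at $v$.
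\begin{enumerate}
\item $F_v/\Q_p$ is unramified and the Hodge--Tate weights lie in $[0,p-1]$.
\item $F_v=\Q_p$, $n\leq 5$, the Hodge--Tate weights lie in $[0,p]$, and $\rb|_{G_{F_v}}$ is cyclotomic-free in the sense of \cite{Bar}.
\item $n=2$ and $\lambda$ is the weight attached to a Serre weight.
\item $n=3$ and $\lambda=0$.
\end{enumerate}
Then $\rb$ is automorphic of weight $\lambda$.
\end{theoremA}

These results fall short of the full conjecture. As in \cite{BLGG}, we assume potential diagonalisability at both ends, and we do not identify which constituents of $V_\lambda\otimes\overline{\F}_p$ occur when it is reducible. As in \cite{LL}, we start from a form in characteristic zero. The condition on $d$ excludes imaginary quadratic fields.

We now describe the method. Let $\rb^*$ be the conjugate dual of $\rb$, suitably twisted. The representation $\rhob=\rb\oplus\rb^*$ is self-dual. It defines an Eisenstein ideal for the quasi-split unitary group $U(n,n)$, and the cohomology of $\GL_n$ appears in the boundary of the Shimura variety. We pass from the boundary to cusp forms on $U(n,n)$, change the weight there, and return to the boundary.

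The return is the main point. After patching, the pseudodeformation space of $\rhob$ near a general reducible point is, up to a smooth factor, the cone on a Segre product $\mathbb{P}^{s^+-1}\times\mathbb{P}^{s^--1}$ with $s^++s^-=dn$. Twisting $\rb$ by characters which exist only after patching, we arrange that $s^\pm\geq 2$. Away from the vertex, the Galois action splits the patched cohomology into $dn+1$ consecutive twists of a single sheaf. If the boundary did not contribute, all these twists would be Cohen--Macaulay. A Koszul complex shows that the cone does not allow so many. This is a form of the classical restriction on Cohen--Macaulay modules of covariants for a torus \cite{Sta}.

The first step is a patched form of the degree shifting of \cite{ACC}. The second uses Harris's tensor product trick \cite{Har,BLGGT} and the finiteness argument of Khare--Wintenberger \cite{KW}. It needs an automorphy lifting theorem for the reducible $\rhob$ without the ordinarity assumed in \cite{SW,ANT,DT}. We obtain one by lifting representations with values in generalised matrix algebras \cite{BC09}. Throughout we use Scholze's ultrapatching \cite{Sch18}, and we treat the resulting Galois cohomology as Sweeting does \cite{Swe}.

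The paper is organised as follows. Section~\ref{s2} proves the lifting lemma on which our Galois-theoretic arguments rest. Section~\ref{s3} applies it to patched deformation rings, and Section~\ref{s4} changes the weight of cusp forms lifting $\rhob$. Section~\ref{s5} collects what we need about the cohomology of $U(n,n)$. Section~\ref{s6} passes between the boundary and cusp forms, and Section~\ref{s7} proves the theorems.

\section{Lifting Eisenstein representations}\label{s2}

Let $E/\Q_p$ be finite, with integers $\cO$, uniformiser $\varpi$ and residue field $k$. We enlarge $E$ without comment. The cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$. Put $\mu=\epsilon^{1-2n}$, and let $c\in G_{F^+}$ be a complex conjugation. For local lifts, $\rho\sim\rho'$ means that they lie on a common irreducible component of the lifting ring, which above $p$ is the crystalline ring of \cite{Kis}. We use the properties of $\sim$ listed in \cite[\S\S1.3--1.4]{BLGGT}. A lift at $v\nmid p$ is \emph{generic} if $H^2$ of its adjoint representation vanishes after inverting $p$. Generic lifts and crystalline lifts are smooth points of the generic fibres of their lifting rings.

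Until Subsection~\ref{choices}, $F$ is any CM field in which the places of $F^+$ above $p$ split. We write $\tilde v$ for a chosen place of $F$ above a split place $v$.

\subsection{Polarised representations}
Fix $m\geq 2$ and put $N=2m$. On $N\times N$ matrices, written in $m\times m$ blocks, define
$$
\begin{pmatrix}\alpha&\beta\\ \gamma&\delta\end{pmatrix}^\dagger=\begin{pmatrix}{}^t\delta&{}^t\beta\\ {}^t\gamma&{}^t\alpha\end{pmatrix}.
$$
Let $A$ be a complete Noetherian local $\cO$-algebra with residue field $k$. For ideals $I^\pm\subset\m_A$, possibly zero, there is a $\dagger$-stable subalgebra
$$
\cA=\cA(I^+,I^-)=\begin{pmatrix}M_m(A)&M_m(I^+)\\ M_m(I^-)&M_m(A)\end{pmatrix}.
$$
A homomorphism $\sigma$ from $G_F$ to the units of $M_N(A)$, or of a quotient $\cA/J\cA$, is \emph{polarised} if $\sigma(cgc)^\dagger\sigma(g)=\mu(g)$. As in \cite[\S2.1]{CHT}, it then extends to a homomorphism from $G_{F^+}$ to a group of the form $(\cA^\times\times A^\times)\rtimes\{1,c\}$. We write $\sigma|_v$ for the restriction of this extension to $G_{F_v^+}$. All lifts are taken with the fixed multiplier. The group $G_{F^+}$ acts on the algebra, with $G_F$ acting by conjugation and $c$ by $-\dagger$.

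For $r$ of dimension $m$ put $r^*(g)=\mu(g)\,{}^tr(cgc)^{-1}$. The block diagonal polarised representations are the $r\oplus r^*$. Fix $\rhob=\rb\oplus\rb^*$ over $k$ and write $M_N(k)=\fn^-\oplus\fl\oplus\fn^+$, where $\fl$ consists of the two diagonal blocks. Call a matrix regular if its eigenvalues are distinct.

\begin{definition}\label{adm}
The representation $\rhob$ is \emph{admissible} if the following hold.
\begin{enumerate}
\item There is $z\in G_F$ with $\rhob(z)$ scalar and $\overline{\epsilon}(z)\neq1$.
\item There is $z'\in G_{F(\zeta_{p^\infty})}$ such that $\rb(z')$ and $\rb^*(z')$ are different scalars.
\item The regular elements of $\rhob(G_{F(\zeta_{p^\infty})})$ span $\fl$.
\end{enumerate}
\end{definition}

Assume from now on that $\rhob$ is admissible. Let $S$ be a finite set of finite places of $F^+$. We require it to contain the places above $p$, those at which $F$ or $\rhob$ ramifies, and at least one place not above $p$. Put $H^\pm=H^1(G_{F^+,S},\fn^\pm)$. The Euler characteristic formula gives $\dim H^\pm\geq dm(m+1)/2\geq2$.

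Put $g^\dagger=\mu(g)cg^{-1}c$ on $\cO[[G_F]]$. Choose $u\in\cO[[G_F]]$ with $u^\dagger=-u$ and $\rhob(u)=\operatorname{diag}(1_m,-1_m)$. In the closed subalgebra generated by $u$, the idempotents belonging to the eigenvalues $\pm1$ are orthogonal and are exchanged by $\dagger$. In the corner cut out by the first, choose matrix units $e_{ab}$ $(1\leq a,b\leq m)$ lifting the standard matrix units $E_{ab}$ of the first block. A polarised lift $\rho$ is \emph{adapted} if $\rho(e_{ab})=E_{ab}$. Every polarised lift is conjugate to an adapted one, which is unique up to conjugation by $\operatorname{diag}(t1_m,1_m)$. Indeed, one chooses a basis for the image of $\sum e_{aa}$ using the $e_{ab}$, and the dual basis for the image of $\sum e_{aa}^\dagger$.

In particular, each class in $H^\pm$ has a unique adapted representative. Let
$$
\fa=\fl\oplus(\fn^+\otimes (H^+)^\vee)\oplus(\fn^-\otimes (H^-)^\vee),
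$$
made into an algebra in which the last two summands form an ideal of square zero. The tautological cocycles define an adapted polarised $\overline{\sigma}\colon G_F\to\fa^\times$.

\subsection{Taylor--Wiles data}
Fix a non-principal ultrafilter on $\mathbb{N}$. Limits over $i$, and the words ``almost all $i$'', refer to it. A \emph{Taylor--Wiles datum} $Q$ is a sequence of sets $Q_i$ of places of $F^+$ outside $S$, all of one size $|Q|$. Each $q\in Q_i$ is required to split in $F$, to have norm $\equiv1$ modulo $p^i$, and to have $\rhob(\Frob_{\tilde q})$ regular. We number the elements of the $Q_i$, and so can speak of $q\in Q$.

Let $\Gamma_F$ be the ultrapower of $G_F$. A \emph{$Q$-representation} is a homomorphism from $\Gamma_F$ to a profinite group which, in every finite quotient, is a limit of continuous homomorphisms from $G_F$ unramified outside $S\cup Q_i$. Continuous representations of $G_F$ will be called \emph{genuine}. Those unramified outside $S$ are $Q$-representations. For $v\in S$ the restriction $\sigma|_v$ of a $Q$-representation is a representation of $G_{F_v^+}$, since this group is topologically finitely generated.

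At $q\in Q$, a lift of $\rhob$ is given by the images $\Phi_q$ of Frobenius and $\Sigma_q$ of a tame generator. Since $\Phi_q$ is residually regular, its spectral idempotents are conjugate to the diagonal ones, and the tame relation makes $\Sigma_q$ commute with them. Thus $\Phi_q$ and $\Sigma_q$ are simultaneously diagonalisable. In particular, lifting at $q$ is unobstructed.

All finite Galois modules below are successive extensions of fixed genuine ones. Their cohomology groups over $G_{F^+,S\cup Q_i}$ therefore have bounded order, and we write $H^j(W)$ for the limit. For lattices we take inverse limits, and for $E$-vector spaces we then invert $p$. These operations are exact, so Poitou--Tate duality and the Euler characteristic formula remain valid.

\begin{definition}
The datum $Q$ is \emph{sufficient} if, for almost all $i$, the map
$$
H^1(G_{F^+,S},\fa^\vee(1))\to\bigoplus_{q\in Q_i}H^1(F_q^+,\fa^\vee(1))
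$$
is injective. It is \emph{complete} if it has the following three properties: $Q=Q'\sqcup Q''$ with $Q'$ sufficient; the matrices $\rhob(\Frob_{\tilde q})$, $q\in Q''$, span $\fl$ for a suitable choice of Frobenius elements; and the places in $Q_i$ have degree one and lie over distinct rational primes unramified in $F$.
\end{definition}

\begin{lemma}\label{TW}
Let $L_1/F$ be a finite Galois extension linearly disjoint from $F(\rhob,\zeta_{p^\infty})$, and let $\gamma\in\Gal(L_1/F)$. There is a complete datum all of whose Frobenius elements map to $\gamma$.
\end{lemma}
\begin{proof}
We may take $z$ and $z'$ trivial on $L_1$. Put $L_2=L_1F(\rhob,\zeta_{p^\infty})$. Let $\mathcal{E}$ be the set of $g\in G_{F(\zeta_{p^\infty})}$ which map to $\gamma$ and have $\rhob(g)$ regular. Then $\rhob(\mathcal{E})$ spans $\fl$.

We claim that $\overline{\sigma}(\mathcal{E})$ spans $\fa$. For $h\in G_{L_2}$ write $\overline{\sigma}(h)=1+w(h)$. As $\mathcal{E}$ is stable under multiplication by $G_{L_2}$, its span contains the span of $w(G_{L_2})\fl$. The latter is stable under conjugation by $\rhob(G_F)$, and so is an $\fl$-bimodule. If it were not the whole radical of $\fa$, a non-zero class in $H^+$ or $H^-$ would vanish on $G_{L_2}$. This is impossible, because $z'$ is central in $\Gal(L_2/F)$ and acts on $\fn^\pm$ by a scalar different from $1$.

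Now let $\psi$ be a cocycle representing a non-zero class in $H^1(G_{F^+,S},\fa^\vee(1))$. The element $z^p$ is central in $\Gal(L_2F(\overline{\sigma})/F)$ and acts on $\fa^\vee(1)$ by a scalar different from $1$. So $\psi(h)\neq0$ for some $h$ fixing $L_2F(\overline{\sigma})$. Choose $g\in\mathcal{E}$ with $\langle\psi(h),\overline{\sigma}(g)\rangle\neq0$. Since $\psi(hg)=\psi(h)+\psi(g)$, we may assume, after replacing $g$ by $hg$ if necessary, that $\langle\psi(g),\overline{\sigma}(g)\rangle\neq0$. As $g$ fixes $\overline{\sigma}(g)\in\fa$, the class of $\psi$ is non-zero at any place with Frobenius close to $g$. The lemma follows from Chebotarev's theorem, by induction on the dimension of the kernel.
\end{proof}

\subsection{The lifting lemma}
Let $J\subset\m_A$ be an ideal, and let $\sigma$ be a polarised $Q$-representation in $\cA/J\cA$ lifting $\rhob$. Its reduction modulo $\m_A\cA$ is unramified at $Q$, and so defines linear maps
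$$
(I^\pm/\m_AI^\pm)^\vee\to H^\pm.
$$
We call $\sigma$ \emph{non-degenerate} if both are injective. In that case the Galois module $\cA/\m_A\cA$ is a quotient of $\fa$. An adapted lift is non-degenerate if $I^\pm$ are the ideals generated by the entries of its off-diagonal blocks. Non-degeneracy survives restriction to a CM Galois extension linearly disjoint from $F(\rhob,\zeta_{p^\infty})$, since $\fn^\pm$ has no invariants over such an extension.

\begin{proposition}\label{lift}
Suppose $Q$ is sufficient and $\sigma$ is non-degenerate. For $v\in S$ let $\sigma_v$ be a lift of $\sigma|_v$ to $\cA$. Then $\sigma$ lifts to a polarised $Q$-representation in $\cA$ whose restriction to each $v\in S$ is conjugate to $\sigma_v$ under $1+J\cA$.
\end{proposition}
\begin{proof}
There are only finitely many lifts to each finite quotient of $\cA$. By compactness it is enough to lift from $\cA/J_1\cA$ to $\cA/J_2\cA$, for open ideals $\m_AJ_1\subset J_2\subset J_1\subset\m_A$.

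The kernel $W=J_1\cA/J_2\cA$ is a quotient of $J_1/J_2\otimes_k\cA/\m_A\cA$, and hence of some $\fa^a$. The cokernel of $W^\vee(1)\to\fa^\vee(1)^a$ has no $z$-invariants, so this map is injective on $H^1$. Therefore every class in $H^1(W^\vee(1))$ which is trivial at $Q$ is zero. By Poitou--Tate duality,
\begin{equation}\label{PT}
H^2(W)\xrightarrow{\sim}\bigoplus_{v\in S\cup Q}H^2(F_v^+,W),\qquad H^1(W)\twoheadrightarrow\bigoplus_{v\in S}H^1(F_v^+,W).
\end{equation}
Lifts exist locally at $S\cup Q$, so the first statement gives a global lift for almost all $i$. The second allows us to correct it at $S$. Finally, as $p$ is odd, any involution lifting $c$ is conjugate to $c$, so a conjugate of the lift is polarised.
\end{proof}

Write $H^1_f(W)\subset H^1(W)$ for the classes which are crystalline above $p$.

\begin{lemma}\label{selmer}
Suppose $Q$ is sufficient and $A=\cO$. Let $\sigma$ be a non-degenerate polarised $Q$-representation in $\cA$ which is crystalline above $p$. Put $W=\cA[1/p]$, and suppose $H^2(F_v^+,W)=0$ for $v\in S$, $v\nmid p$. Then
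$$
\dim H^1_f(W)=\dim H^0(W)+N|Q|+\nu(W)-d\dim W^{c},
$$
where $\nu(W)$ is the number of negative Hodge--Tate weights of $W$, summed over the $d$ embeddings of $F^+$.
\end{lemma}
\begin{proof}
At $q\in Q$ the module $\cA$ is the sum of a trivial module of rank $N$ and a module without cohomology. So the vanishing which gave \eqref{PT} passes by d\'evissage from $\cA/\varpi$ to every $\cA/\varpi^a$. Hence \eqref{PT} holds for $W$, and $\dim H^2(F_q^+,W)=N$. All complex conjugations have fixed spaces of the same dimension on $W$, because $\mu$ takes the same value on all of them. Now apply the local and global Euler characteristic formulas.
\end{proof}

\section{Patched deformation rings}\label{s3}

\subsection{A graded deformation ring}\label{rings}
Fix regular Hodge--Tate weights in dimension $N$. For $v\in S$ let $R_v$ be the lifting ring of $\rhob|_v$, crystalline with these weights if $v\mid p$, and put $R^{\mathrm{loc}}=\widehat{\bigotimes}R_v$. Let $R_i$ represent the adapted polarised lifts of $\rhob$ which are unramified outside $S\cup Q_i$ and whose restrictions factor through the $R_v$. The corresponding functor of $Q$-representations is represented by the Noetherian ring $R=\varprojlim_a\lim_iR_i/\m_{R_i}^a$.

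Conjugation by $\operatorname{diag}(t1_m,1_m)$ grades each $R/\m_R^a$. Let $P$, $B^+$ and $B^-$ be the parts of $R$ of degrees $0$, $1$ and $-1$, and put $I=B^+B^-$. Define $P_i$ and $I_i$ likewise. The $P$-modules $B^\pm$ are generated by the off-diagonal entries of the universal lift. An entry of a diagonal block is the trace of an element of the group algebra, and so is the product of two entries from opposite off-diagonal blocks. Hence $P$ is topologically generated by traces. As $R$ is generated in degrees $0$ and $\pm1$, we also have $P=\varprojlim_a\lim_iP_i/\m_{P_i}^a$.

The closed set $V(I)\subset\Spec P$ classifies the block diagonal lifts. We call its points \emph{reducible}, and the others \emph{irreducible}. On the complement of $V(I)$ the modules $B^\pm$ are mutually inverse line bundles, since $B^+=bP$ wherever $bb'$ is a unit for some $b\in B^+$, $b'\in B^-$. There the universal lift acts on the vector bundle
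\begin{equation}\label{bundle}
\mathcal{W}=(B^+)^m\oplus P^m,
\end{equation}
with absolutely irreducible fibres. At an irreducible $E$-point, the completion of $R$ is a power series ring in one variable over that of $P$.

Let $\Delta_i$ be the $p$-part of $\prod_{q\in Q_i}(k(q)^\times)^N$, and put $S_\infty=\cO[[\Z_p^{N|Q|}]]$. Ordering the eigenvalues of the $\rhob(\Frob_{\tilde q})$, the eigenvalues of the $\Sigma_q$ give compatible maps $\cO[\Delta_i]\to P_i$ and $S_\infty\to P$. Let $\Lambda\subset S_\infty$ be the subring of series which are symmetric in the $N$ variables belonging to each $q$. It is a power series ring over $\cO$ in $N|Q|$ variables, and $S_\infty$ is finite free over it. The map $\Lambda\to P$ does not depend on the orderings.

We use the standard presentation of a global lifting ring over the local ones (\cite[\S2.2]{CHT}, \cite[\S4.2]{BG}). With a framing at each place of $S\cup Q_i$ and one global framing, the number of generators exceeds the number of relations by $N^2-dN(N-1)/2$. The local ring at $q$ is a power series ring in $N^2$ variables over the group ring of the corresponding factor of $\Delta_i$. The global framing adds $N^2-1$ variables to $R_i$. Hence, for almost all $i$,
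\begin{equation}\label{pres}
R_i[[Z_1,\dots,Z_a]]\cong R^{\mathrm{loc}}[\Delta_i][[X_1,\dots,X_g]]/(f_{i,1},\dots,f_{i,h}),
\end{equation}
where $a,g,h$ are independent of $i$ and $\dim R^{\mathrm{loc}}+g-h-a=2$. The limit is a presentation of $R$ over $R^{\mathrm{loc}}\widehat{\otimes}S_\infty$. It shows that $R[1/p]$ has dimension at least $N|Q|+1$ at each closed point.

\begin{lemma}\label{regular}
If $Q$ is sufficient, then $P[1/p]$ is regular of dimension $N|Q|$ at every irreducible $E$-point which is generic at all $v\in S$, $v\nmid p$.
\end{lemma}
\begin{proof}
The tangent space is $H^1_f(\ad\rho)$. We have $\nu(\ad\rho)=dN(N-1)/2=d\dim(\ad\rho)^c$, so it has dimension $N|Q|$ by Lemma~\ref{selmer}. This matches the lower bound given by \eqref{pres}.
\end{proof}

\subsection{Reducible points}
In this subsection $m=n$. A collection of crystalline lifts $r\oplus r^*$ at the places above $p$ is \emph{separated} if, for each $\tau$, the $\tau$-Hodge--Tate weights of $r$ are distinct and are either all smaller or all larger than those of $r^*$. Which alternative holds depends only on $\tau|_{F^+}$. Let $e$ be the number of embeddings of $F^+$ for which they are larger, and put
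$$
s^+=(d-e)n^2-\tfrac12dn(n-1),\qquad s^-=en^2-\tfrac12dn(n-1).
$$
These are the values of $\nu(W)-d\dim W^c$ on the two off-diagonal blocks, and $s^++s^-=dn$. The value on the sum of the diagonal blocks is $-dn$.

A \emph{balanced local datum} is a collection of block diagonal lifts $\varrho_v$ of $\rhob|_v$ to $\cO$, for $v\in S$, which are generic for $v\nmid p$, and are crystalline and separated above $p$ with $s^\pm\geq2$.

\begin{proposition}\label{general}
Let $(\varrho_v)$ be a balanced local datum and let $Q$ be complete. There is a reducible $\cO$-point $x$ of $\Spec P$, with representation $\rho_x$, which has the following properties.
\begin{enumerate}
\item For each $v\in S$ we have $\rho_x|_v\sim\varrho_v$, and $\rho_x|_v$ is generic if $v\nmid p$.
\item For each $q\in Q''$ the eigenvalues of $\Sigma_q$ at $x$ are multiplicatively independent.
\item The $P_x$-module $B_x^\pm$ is generated by $s^\pm$ elements, and $(P/I)_x$ has dimension $N|Q|+1-dn$.
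\item The ring $P_x$ is a domain of dimension $N|Q|$.
\end{enumerate}
\end{proposition}
\begin{proof}
Apply Proposition~\ref{lift} with $I^\pm=0$. It gives a block diagonal $Q'$-representation $x_0$ with local restrictions $\varrho_v$. It also shows that $P/I$, after adding framings, is formally smooth over the block diagonal local lifting rings. Hence $(P/I)[1/p]$ is smooth at $x_0$. Its dimension there is $N|Q|+1-dn$, by Lemma~\ref{selmer}. By the same lemma applied to $Q'$, the tangent vectors unramified at $Q''$ have codimension $N|Q''|$. So the eigenvalues of the $\Sigma_q$, $q\in Q''$, form part of a system of coordinates at $x_0$.

The $E$-points of $V(I)$ near $x_0$ form a $p$-adic manifold. By Baire's theorem we can choose $x$ in it which satisfies (1) and (2), and at which $B^\pm/IB^\pm$ are locally free over $P/I$. Write $\ad\rho_x[1/p]=\fn_x^-\oplus\fl_x\oplus\fn_x^+$. The tangent space of $R$ at $\rho_x$ is the sum of the three groups $H^1_f$, and $H^1_f(\fn^\pm_x)=\operatorname{Hom}_P(B^\pm,E)$.

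We claim that $\dim H^1_f(\fn_x^+)\leq s^+$. Let $b$ be a non-zero class in this group. After scaling, it defines a non-degenerate representation in $\cA(\varpi\cO,0)$. Let $W$ be the corresponding module, which is an extension of $\fl_x$ by $\fn_x^+$. We have $H^0(W)=0$, so Lemma~\ref{selmer} gives
$$
\dim H^1_f(W)=N|Q|-dn+s^+.
$$
A class in $H^1_f(\fl_x)$ is a point $P/I\to E[\varepsilon]$ above $x$. By local freeness, $b\colon B^+\to E$ lifts to a $P$-linear map $B^+\to E[\varepsilon]$. This defines a crystalline block triangular representation over $E[\varepsilon]$. Hence $H^1_f(W)\to H^1_f(\fl_x)$ is surjective. The kernel of $H^1(\fn_x^+)\to H^1(W)$ is the image of the line $H^0(\fl_x)$. Therefore
$$
\dim H^1_f(W)\geq(N|Q|+1-dn)+(\dim H^1_f(\fn_x^+)-1).
$$
This proves the claim. The same argument applies to $\fn_x^-$, and (3) follows.

The tangent space of $R$ at $\rho_x$ thus has dimension at most $N|Q|+1$. By \eqref{pres}, $R$ is regular there and both inequalities are equalities. Its completion is a power series ring with $s^+$ variables of degree $1$, $s^-$ of degree $-1$, and the rest of degree $0$. The completion of $P_x$ is the degree zero part, which gives (4).
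\end{proof}

Let $Y$ be the irreducible component of $\Spec P$ through $x$. It is the image of the component $\widetilde{Y}$ of $\Spec R$ through $\rho_x$. It has the same dimension as $\Lambda$, and is not contained in $V(I)$.

\begin{lemma}\label{genuine}
Suppose $Y$ is finite over $\Lambda$. Then $Y$ has a Zariski dense set of points $y$ of the following kind. The point $y$ lies over a finite order character $\chi$ of $\Z_p^{N|Q|}$. It is the limit of genuine irreducible representations $\rho_i$, which are points of $R_i$ over $\chi$ with values in a fixed finite extension of $\cO$, and which satisfy $\rho_i|_v\sim\varrho_v$ for $v\in S$.
\end{lemma}
\begin{proof}
The map $Y\to\Spec S_\infty$ is finite and surjective. There is a dense open subset of $Y[1/p]$ on which $P$ is \'etale over $S_\infty$, the representation is irreducible, and its local restrictions are generic away from $p$. The points of this subset lying over finite order characters $\chi$ are dense.

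Lift such a point $y$ to a point $\rho$ of $\widetilde{Y}$. The fibre of $R$ over $\chi$ has a one-dimensional tangent space at $\rho$. Hence the functions $\lim_if_{i,j}$ of \eqref{pres} have independent differentials at the corresponding smooth point of $R^{\mathrm{loc}}[[X_1,\dots,X_g]][1/p]$. By the implicit function theorem, the $f_{i,j}$ have common zeros converging to this point. These are the $\rho_i$.
\end{proof}

\subsection{Connecting irreducible points}

\begin{proposition}\label{connect}
Suppose that every $v\in S$ splits in $F$, and that $\rhob$ is trivial on $G_{F_{\tilde v}}$. Let $\rho_1$ and $\rho_2$ be irreducible $\cO$-points of $R$ with $\rho_1|_v\sim\rho_2|_v$ for $v\in S$. Suppose that $\rho_1|_v$ is generic over every finite extension when $v\nmid p$.

Then there is a CM extension $F'/F$, Galois of $p$-power degree and linearly disjoint from $F(\rhob,\zeta_{p^\infty})$, with the following property. If $Q^+$ is a sufficient datum over $F'$ containing the places above $Q$, then the restrictions of $\rho_1$ and $\rho_2$ lie on one irreducible component of the corresponding space $\Spec P^+$.
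\end{proposition}
\begin{proof}
Let $t_j^\pm\in\varpi\cO$ generate the ideals of off-diagonal entries of $\rho_j$, and put $\cA_j=\cA(t_j^+\cO,t_j^-\cO)$. Reducing $\rho_j$ modulo $\varpi\cA_j$ gives non-zero classes $b_j^\pm\in H^\pm$. We first construct two families over $F$.

The first interpolates these classes. Fix bases of $H^\pm$. Choose vectors $\beta_j^\pm$ over $\cO$ such that $\beta_j^\pm/t_j^\pm$ lifts the coordinate vector of $b_j^\pm$. Since $\dim H^\pm\geq2$, we can make $\beta_1^\pm$ and $\beta_2^\pm$ linearly independent over $E$. Let $I^\pm\subset A=\cO[[X]]$ be generated by the coordinates of
$$
\beta_1^\pm+X(\beta_2^\pm-\beta_1^\pm)/\varpi,
$$
and put $\cA=\cA(I^+,I^-)$. By linear independence, $I^\pm$ contains a power of $\varpi$. Choose $a$ with $\varpi^aM_N(A)\subset\varpi\cA$. Our generators define surjections $(H^\pm)^\vee\to I^\pm/\m_AI^\pm$. These carry $\overline{\sigma}$ to a non-degenerate representation in $\cA/\m_A\cA$. At $X=0$ and $X=\varpi$ it specialises to $\rho_1$ modulo $\varpi\cA_1$ and to $\rho_2$ modulo $\varpi\cA_2$.

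The second interpolates the local restrictions. They lie on an irreducible component $\Spec A_0$ of $\Spec R^{\mathrm{loc}}$. The normalisation of its rigid generic fibre is connected \cite[Theorem 2.3.1]{Con}, and is an increasing union of affinoids. So both points lift to the spectrum of one affinoid integral domain. For large $j$ the elements of $\m_{A_0}^j/\varpi$ are topologically nilpotent in this domain. Together with $A_0$ they generate a complete Noetherian local domain $A'$. Over $A'$ we have lifts $\sigma_v$ which specialise to $\rho_1|_v$ and $\rho_2|_v$ at two points $z_1,z_2\colon A'\to\cO$. By construction $\sigma_v$ has finite image modulo $\varpi^a$.

Choose $F'$ so that, at all places $w$ above $S$, both $\overline{\sigma}$ and $\sigma_v$ modulo $\varpi^a$ become trivial. The local extensions to be killed are $p$-extensions, so $F'$ can be built from cyclic extensions of degree $p$ by the Grunwald--Wang theorem. We now work over $F'$.

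Apply Proposition~\ref{lift} to $\cA$, with the constant local lifts $\rho_1|_w$. We obtain a family over $\cO[[X]]$. Its specialisations $\rho_1'$ and $\rho_2'$ satisfy $\rho_j'\equiv\rho_j$ modulo $\varpi\cA_j$, and $\rho_j'|_w=g_{j,w}\rho_1|_wg_{j,w}^{-1}$ with $g_{j,w}\in1+\varpi\cA_j$.

Next we join $\rho_2'$ to $\rho_2$. The points $(z_1,\varpi)$ and $(z_2,0)$ give a surjection $A'[[X]]\to\cO\times_k\cO$. The pair $(\rho_2',\rho_2)$ is a non-degenerate representation in $\cA_2\otimes(\cO\times_k\cO)$. The conjugate of $\sigma_v|_w$ by $1+X(g_{2,w}-1)/\varpi$ lifts its restriction at $w$ to $\cA_2\otimes A'[[X]]$. So Proposition~\ref{lift} gives a family over the domain $A'[[X]]$ passing through $\rho_2'$ and $\rho_2$. The same argument, with the constant family $\rho_1|_v$ in place of $\sigma_v$, joins $\rho_1'$ to $\rho_1$.

Each of the three families maps into an irreducible component of $\Spec P^+$. The points $\rho_1'$ and $\rho_2'$ are regular by Lemma~\ref{regular}, so these components coincide.
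\end{proof}

\section{Automorphic components}\label{s4}

\subsection{Unitary groups}\label{unitary}
Call a genuine representation \emph{automorphic} if it is attached to a regular algebraic cuspidal representation of $\GL_N(\mathbb{A}_F)$.

Consider a unitary group in $N$ variables which is quasi-split at all finite places. We take it either totally definite, or quasi-split with $F$ containing an imaginary quadratic field. A cohomological discrete automorphic representation has a base change to $\GL_N$, which is an isobaric sum of conjugate self-dual discrete representations (\cite{Lab}, \cite[Theorem 2.3.3]{ACC}). Suppose that its Galois representation, Tate twisted to have multiplier $\mu$, has reduction $\rhob$. By Definition~\ref{adm}, $\rb$ is irreducible and $\rb^*$ is not a cyclotomic twist of $\rb$. So there is only one summand, and it is cuspidal.

The Galois representation $\rho$ therefore satisfies local--global compatibility and is pure (\cite[Theorem 2.1.1]{BLGGT}, \cite{Car}). In particular it is generic over every finite extension at each $v\nmid p$. It preserves a symmetric pairing: this is \cite{BC11} if $\rho$ is irreducible, and is clear if $\rho=r\oplus r^*$. Write $\rho$ in an adapted basis over $\overline{\Q}_p$. By the description of its entries in terms of traces, a conjugate by some $\operatorname{diag}(t1_m,1_m)$ is integral and lifts $\rhob$.

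Now take a level $K$ which is hyperspecial above $p$ and outside $S$. Let $K_0(Q_i)\subset K$ be the subgroup which is Iwahori at $Q_i$, and let $K_1(Q_i)$ be its normal subgroup with quotient $\Delta_i$. By the above, the Hecke algebra of the forms of level $K_1(Q_i)$ lifting $\rhob$ is a quotient of $P_i$. At $q\in Q_i$ these forms are irreducible principal series, since $\rhob(\Frob_{\tilde q})$ is regular. Hence the actions of $\Lambda$ through $P_i$ and through the diamond operators agree. Moreover, every such form of level $K_0(Q_i)$ is old.

\begin{proposition}\label{RT}
Suppose that $F/F^+$ is unramified at all finite places, that every place of $S$ splits in $F$, and that $Q$ is sufficient. Let $\rho_1$ be a genuine irreducible automorphic point of $R$, unramified outside $S$. Then the irreducible component $Z$ of $\Spec P$ through $\rho_1$ is finite over $\Lambda$. Every genuine point of $Z$ unramified outside $S$ is automorphic.
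\end{proposition}
\begin{proof}
The hypothesis on $F$ forces $d$ to be even, so a totally definite group as above exists. By \cite{Lab}, $\rho_1$ arises from a form on it of some neat level $K$. The localised modules of algebraic modular forms of level $K_1(Q_i)$ are free over $\cO[\Delta_i]$. Their ranks are bounded, because the forms of level $K_0(Q_i)$ are old. Their limit is a $P$-module which is finite free over $S_\infty$. Its support is therefore finite over $\Lambda$ and has pure dimension $\dim\Lambda$. The support contains $\rho_1$, and so contains $Z$ by Lemma~\ref{regular}. A genuine point of $Z$ unramified outside $S$ lies over the trivial character. It is thus a limit of eigensystems of level $K_0(Q_i)$, and these belong to the finite set of eigensystems of level $K$.
\end{proof}

\subsection{Auxiliary choices}\label{choices}
From now on $F$, $\pi$ and $\rb$ are as in Theorem~\ref{thmA}, $\rhob=\rb\oplus\rb^*$, and $N=2n$. We will also apply the preceding results to a residual representation of dimension $N^2$. Let $L$ be the Galois closure of $F$ over $\Q$.

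\begin{definition}\label{large}
The representation $\rb$ has \emph{large image} if the following hold.
\begin{enumerate}
\item The Galois closure over $\Q$ of the field cut out by $\ad\rb$ does not contain $\zeta_p$.
\item $M_n(\overline{\F}_p)$ is spanned by the $\rb(g)$ with $g\in G_{F(\zeta_{p^\infty})}$ such that $\rb(g)^{2n}$ and $\rb(cgc)^{2n}$ are regular.
\end{enumerate}
\end{definition}

Both conditions hold if $\SL_n(\F_q)\subset\rb(G_F)\subset\overline{\F}_p^\times\GL_n(\F_q)$, with $q$ large in terms of $n$, and $[L(\zeta_p):L]\nmid n$. For (1), a subdirect product of non-abelian simple groups is perfect, so the Galois group over $L$ of the field in question has abelianisation killed by $n$. For (2), take $g$ at random in the closed commutator subgroup of $G_F$. Each of $\rb(g)$ and $\rb(cgc)$ is uniformly distributed in $\SL_n(\F_q)$. So the probability that the regularity condition fails, or that $\rb(g)$ lies in a given hyperplane, is $O_n(1/q)$.

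Theorem~\ref{thmA} is unaffected by twisting by a finite order character unramified above $p$.

\begin{lemma}\label{twist}
After such a twist there is a set $S$, consisting of all the places above a finite set of primes which includes those ramified in $F$ or for $\pi$, such that the following hold.
\begin{enumerate}
\item The representation $\rhob$ is admissible. Moreover $\fl$ is spanned by the $\rhob(g)$ with $g\in G_{F(\zeta_{p^\infty})}$ and $\rhob(g)^N$ regular.
\item There is $z\in G_L$ with $\overline{\epsilon}(z)\neq1$ such that $\rhob$ is scalar on every $G_\Q$-conjugate of $z$.
\item For $v\in S$, $v\nmid p$, we have $H^*(F_v^+,\fn^\pm)=0$. Hence every lift of $\rhob|_v$ is conjugate to a block diagonal one.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $k_0\supset\F_{p^2}$ be a large finite field over which $\rb$ is defined, and put $a=|k_0^\times|$. Let $T$ be a finite set of places generating the class group of $F$. Choose a place $u$, above a large prime which splits completely in $F$, such that $a$ divides $|k(u)^\times|$ and all $T$-units are $a$-th powers modulo $u$. Class field theory gives $\chi_1\colon G_F\to k_0^\times$, ramified only at $u$, which maps the inertia group onto $k_0^\times$.

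Consider the finite set of primes consisting of $p$, the prime below $u$, and the primes ramified in $F$ or for $\pi$. Let $l$ be a large prime. By Kummer theory and Chebotarev's theorem there is a Dirichlet character $\chi_2$ of order $l$ which is non-trivial at each prime in this set, and whose conductor is a large prime split in $F$. Add the conductor to the set to obtain $S$, and twist by the Teichm\"uller lift of $\chi_1\chi_2$.

Each decomposition group at $S$ now contains an element which acts on $\fn^\pm$ and $\fn^\pm(1)$ by a scalar of order $l$. This gives (3). For (2), Definition~\ref{large}(1) gives $z$ with $\overline{\epsilon}(z)\neq1$ whose conjugates all act on $\rb$ by scalars. Multiplying $z$ by inertia elements at the two new primes, we can make all these scalars equal to one square root of $\overline{\mu}(z)$.

For (1), an inertia element at $u$ acts on $\rhob$ by $\operatorname{diag}(t1_n,1_n)$, where $t\in k_0^\times$ is arbitrary. This provides $z'$. If $g$ is as in Definition~\ref{large}(2), then $t\rb(g)\oplus\rb^*(g)$ has regular $N$-th power for all but at most $Nn^2$ values of $t$. These matrices span $\fl$, since the set of such $g$ is stable under $g\mapsto cg^{-1}c$.
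\end{proof}

Choose a cyclic totally real extension $F_\theta^+/F^+$ of degree $N$ which is split at $S$ and linearly disjoint from $F(\rhob,\zeta_{p^\infty})$. Put $F_\theta=FF_\theta^+$. Let $\phi$ be a $k$-valued character of $G_{F_\theta}$, of a new large prime order $l$, which is ramified at just one place, that place being completely split over $F^+$. Put $\overline{\theta}=\phi/\phi^c$, and write $\Ind$ for induction from $F_\theta$ to $F$. Then $\Ind\overline{\theta}$ has image $\mu_l\wr\Z/N$, and its splitting field is linearly disjoint from $F(\rhob,\zeta_{p^\infty})$ over $F$. Let $\Omega$ be the compositum of these two fields.

If $\theta\theta^c=1$ then $\Ind\theta$ carries the symmetric pairing $\sum_gf(g)f'(cgc)$, where $g$ runs over $G_{F_\theta}\backslash G_F$. So tensoring with $\Ind\theta$ preserves polarised representations.

The representation $\rhob\otimes\Ind\overline{\theta}$ is admissible. Only the third condition needs checking. Suppose that $\rhob(g)^N$ is regular. Suppose also that $h\in\mu_l\wr\Z/N$ is a monomial matrix for which the products of the entries along different cycles are different. Then $\rhob(g)\otimes h$ is regular. For large $l$ such matrices $h$ span $M_N(k)$, and the condition follows from Lemma~\ref{twist}(1).

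Call $F'=FF'^+$ \emph{harmless} if $F'^+$ is totally real and its Galois closure over $F^+$ is soluble and linearly disjoint from $\Omega$. Passing to such a field preserves admissibility and the irreducibility of lifts. We continue to write $S$ for the places above $S$. A harmless extension can be enlarged to one whose completions at finitely many places contain prescribed local extensions \cite[Lemma 4.1.2]{CHT}.

\subsection{The tensor product trick}
Suppose that for each $v\in S$, $v\nmid p$, we are given a block diagonal lift $\varrho_v$ of $\rhob|_v$ which is generic over every finite extension. A \emph{seed} is a genuine irreducible automorphic polarised lift $\rho_1$ of $\rhob$, over a harmless field, with the following local behaviour. It is crystalline and potentially diagonalisable above $p$. It satisfies $\rho_1|_w\sim\varrho_v|_w$ for $w\mid v\in S$, $v\nmid p$. It is potentially unramified elsewhere.

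\begin{proposition}\label{transfer}
Let $F_0\subset F_1$ be harmless. Over $F_0$, extend the restrictions of the $\varrho_v$ to a balanced local datum which is potentially diagonalisable above $p$. Let $\rho_1$ be a seed over $F_1$ such that $\rho_1|_w\otimes\varrho_v|_w$ has regular Hodge--Tate weights for all $w\mid v\mid p$.

Then there is a complete datum $Q$ over $F_0$ for which the component $Y$ given by Proposition~\ref{general} is finite over $\Lambda$. Moreover, the representations $\rho_i$ of Lemma~\ref{genuine} are automorphic, and so are seeds over $F_0$.
\end{proposition}
\begin{proof}
Enlarge $F_1$ so that, above $p$, both $\rho_1|_w$ and $\varrho_v|_w$ connect to sums of characters. An algebraic character $\theta$ of $G_{F_\theta F_1}$ with $\theta\theta^c=1$ can be given arbitrary Hodge--Tate weights at the places above the chosen $\tilde w$ \cite[\S A.2]{BLGGT}. Multiplying by a Teichm\"uller lift, we can also make it reduce to $\overline{\theta}$. Choose $\theta_1$ and $\theta_2$ in this way, with the weights of the two sums of characters.

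Crystalline characters with the same weights differ by an unramified character. So there is a harmless $F_2\supset F_1$ over which
$$
\Ind\theta_1|_w\sim\rho_1|_w,\qquad\Ind\theta_2|_w\sim\varrho_v|_w\qquad(w\mid v\mid p).
$$
We choose $F_2$ so that the following also hold. The extensions $F_2/F_2^+$ and $F_\theta F_2/F_2$ are unramified at all finite places. The places in $S$ split in $F_2/F_2^+$, and $\rhob$ and $\Ind\overline{\theta}$ are trivial at them. The $\theta_j$ are unramified away from $p$, and $\rho_1$ is unramified outside $S$.

By Lemma~\ref{TW}, choose a complete $Q$ whose Frobenius elements are trivial on the Galois closure of $F_2$ and act on $\Ind\overline{\theta}$ by a regular diagonal matrix. The places of $F_2^+$ above $Q$ then form a Taylor--Wiles datum for $\rhob\otimes\Ind\overline{\theta}$.

Let $\rho$ be an irreducible $\cO$-point of $\widetilde{Y}$. Over $F_2$ consider
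$$
\Theta_1=\rho_1\otimes\Ind\theta_2,\qquad\Theta(\rho)=\rho\otimes\Ind\theta_1.
$$
Both are irreducible, since the off-diagonal classes of $\rho_1$ and $\rho$ remain non-zero after tensoring. The first is automorphic, by soluble base change and cyclic automorphic induction \cite{AC}. They are related by $\sim$ at each place of $S$. Above $p$ this is because both connect to $\rho_1|_w\otimes\varrho_v|_w$. Elsewhere it is because $\varrho_v|_w$ lies on a unique component. By Propositions~\ref{connect} and~\ref{RT} there is an extension $F'/F_2$ over which $\Theta(\rho)$ lies on the component $Z$ through $\Theta_1$, and $Z$ is finite over the corresponding ring $\Lambda^+$.

There are only countably many fields $F'$, and we may fix one datum $Q^+$ for each. By Baire's theorem, applied to a neighbourhood of $\rho_x$ in $\widetilde{Y}(\cO)$, a single $F'$ works for a Zariski dense set of $\rho$. For this $F'$, the map $\Theta$ sends all of $Y$ into $Z$.

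Let $\mathfrak{p}\in Y$ lie over the closed point of $\Spec\Lambda$. Then $\Theta(\mathfrak{p})$ lies over the closed point of $\Spec\Lambda^+$, and so is the closed point of $Z$. Thus, modulo $\mathfrak{p}$, the eigenvalues of each element of $\Gamma_{F'}$ on the universal lift are algebraic over $k$. Taking powers, the same holds for $\Gamma_{F_0}$. So all traces in $P/\mathfrak{p}$ lie in $k$, and $\mathfrak{p}$ is the maximal ideal. By Nakayama's lemma $Y$ is finite over $\Lambda$.

Finally let $\rho_i$ be as in Lemma~\ref{genuine}. It has finite inertial image at $Q_i$, so we may enlarge $F_2$ until it is unramified outside $S$. Propositions~\ref{connect} and~\ref{RT} then show that $\Theta(\rho_i)$ is automorphic over a soluble extension $F'$. This representation is induced from $\rho_i|_{F_\theta F'}\otimes\theta_1$. Hence $\rho_i|_{F_\theta F'}$ is automorphic by \cite[Lemma 2.2.4]{BLGGT}, and $\rho_i$ is automorphic by soluble descent \cite[Lemma 2.2.2]{BLGGT}.
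\end{proof}

\section{The cohomology of $U(n,n)$}\label{s5}

\subsection{Patched complexes}
Let $\widetilde{G}$ be the quasi-split unitary group in $N$ variables. Let $\widetilde{K}$ be a neat level, hyperspecial above $p$ and outside $S$. The locally symmetric space $\widetilde{X}_{\widetilde{K}}$ has complex dimension $D=dn^2$, while $X_K$ has real dimension $D-1$. Fix regular Hodge--Tate weights in dimension $N$, and let $\widetilde{V}$ be the corresponding local system. Fix a complete datum $Q$. We use the unramified Hecke operators above the primes which split in the given imaginary quadratic subfield of $F$, and we localise all cohomology at the ideal of $\rhob$. We need three known facts.

\begin{itemize}
\item By Lemma~\ref{twist}(2), $\rhob$ is decomposed generic. It has length two, and $F^+\neq\Q$. So the theorem of Caraiani--Scholze \cite[Theorem 1.1]{CS} applies. It says that with coefficients in $\widetilde{V}/\varpi$, at any level, $H^j=0$ for $j<D$ and $H^j_c=0$ for $j>D$.
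\item Only the Siegel stratum contributes to the cohomology of the Borel--Serre boundary \cite[Theorem 3.4.2]{ACC}. At level $\widetilde{K}_1(Q_i)$, this stratum is a union of boundedly many torus bundles over spaces $X_{K_1(Q_i)}$. Here $K$ runs over finitely many levels hyperspecial at $p$, and $K_1(Q_i)$ has level at both places above each $q$. The Hecke algebra of $\GL_n$ acts on the cohomology of the stratum. That of $\widetilde{G}$ acts through the Satake homomorphism, which corresponds to $r\mapsto r\oplus r^*$ (\cite[\S3]{NT}, \cite[\S4.1]{CN}).
\item Localised at $\rb$ or $\rb^*$, the cohomology of $X_{K_0(Q_i)}$ is a sum of boundedly many copies of that of $X_K$ \cite[Theorem 3.1.1 and \S6.5]{ACC}.
\end{itemize}

It follows that the mod~$\varpi$ cohomology of $\widetilde{X}_{\widetilde{K}_0(Q_i)}$ has bounded dimension. Outside degree $D$ it is controlled by the boundary. The Euler characteristic can be computed in characteristic zero, where the interior cohomology is bounded by Subsection~\ref{unitary}. The same holds with compact supports.

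We may therefore take limits of minimal complexes over $\cO[\Delta_i]$, as in \cite{CG,Sch18}. From compactly supported, ordinary and boundary cohomology we obtain an exact triangle
$$
\cC_c\to\cC\to\cC_\partial\to
$$
of perfect complexes over $S_\infty$, and hence over $\Lambda$. The complex $\cC$ is represented by free modules in degrees $\geq D$, and $\cC_c$ by free modules in degrees $\leq D$. The ultraproduct $\T$ of the abstract Hecke algebras acts on these complexes in the derived category. By Chebotarev's theorem it surjects onto $P$. Put
$$
M=\operatorname{im}\big(H^D(\cC_c)\to H^D(\cC)\big).
$$
This is a finite torsion-free $\Lambda$-module.

Suppose that $\Delta_i$-equivariant endomorphisms $\xi_i$ of $H^D_c$ at level $i$ induce zero on the interior cohomology $H^D_!$. Then their limit kills $M$. Indeed, lift $\xi_i$ to a matrix on the top term of the minimal complex. The hypothesis says that its product with the matrix of the map to the bottom term of the other complex is zero, and this condition passes to the limit. Now $H^D_!$ is $p$-torsion-free and is spanned rationally by discrete automorphic forms. So identities on $M$ can be checked on such forms. In particular $\Lambda\otimes\T$ acts on $M$ through $P$.

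\subsection{The boundary}
For a weight $\kappa$ of $\GL_n$, let $\cC(K,\kappa)$ be the limit of the complexes $R\Gamma(X_{K_1(Q_i)},V_\kappa)_\m$. If it is non-zero, then $\rb$ is automorphic of weight $\kappa$, by Nakayama's lemma.

\begin{lemma}\label{boundary}
Let $x=r\oplus r^*$ be a reducible $\cO$-point of $P$ which is separated with invariant $e$, and let $\kappa$ be the weight of $r$.
\begin{enumerate}
\item If the Hecke eigenvalues of $x$ occur in $H^*(\cC_\partial)[1/p]$, then $\rb$ is automorphic of weight $\kappa$.
\item Let $K$ be one of the levels occurring in the boundary. If the Hecke eigenvalues of $r$ occur in $H^a(\cC(K,\kappa))[1/p]$, then those of $x$ occur in $H^{a+en^2}(\cC_\partial)[1/p]$.
\item The support of $H^*(\cC_\partial)[1/p]$ and the image of $V(I)[1/p]$ both lie in a closed subset of $\Spec\Lambda[1/p]$ of codimension at least $d-1$.
\end{enumerate}
\end{lemma}
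\begin{proof}
Take the limit of the Leray spectral sequences of the torus bundles, and invert $p$. By Kostant's theorem, the cohomology of the fibres is a sum of local systems $V_{\kappa(w)}$, placed in degrees $\ell(w)$. The index $w$ chooses, for each embedding of $F^+$, a subset of $n$ of the $2n$ Hodge--Tate weights, and $\kappa(w)$ has the chosen weights. Choosing the smallest $n$ contributes $0$ to $\ell(w)$, and choosing the largest $n$ contributes $n^2$. So the $E_2$-page is a sum of groups $H^a(\cC(K,\kappa(w)))[1/p]$, and of their analogues for $\rb^*$.

An eigensystem occurring in the $w$-term has an associated $Q$-representation $r'$. This follows from \cite{Sch15}, in the form \cite[Theorem 2.3.7]{ACC}, because the nilpotent ideals there have bounded exponent. The action of the centre shows that the $\tau$-Hodge--Tate weight of $\det r'$ is the sum of the weights chosen by $w$. If $r'=r$, then by separation this sum is as small or as large as possible. It therefore determines $w$, and we have $\kappa(w)=\kappa$ and $\ell(w)=en^2$.

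Thus, after localising at $r$, the spectral sequence has only one row. This proves (2). In (1) some $r'$ with $r'\oplus r'^*\cong r\oplus r^*$ occurs, so $r'$ is $r$ or $r^*$. The two cases are exchanged by the automorphism $g\mapsto{}^tg^{-c}$ of $\GL_n$ and a twist by a power of the norm. So some $\cC(K,\kappa)$ is non-zero.

For (3), note that $\Ind_F^{F^+}k$ is a quotient of $\fa$. Sufficiency and Kummer theory then show that $\cO_F^\times/(\cO_F^\times)^p$ injects into $\Delta_i/p$, where a unit $\eta$ maps to the diamond operator $\langle\eta\rangle$ of the corresponding scalar matrix in $\GL_n$. So the $\langle\eta\rangle$ generate a submodule of $\Z_p^{N|Q|}$ of rank $d-1$. For $\eta$ in a subgroup of finite index, $\langle\eta\rangle$ acts on $\cC(K,\kappa(w))$ by the scalar prescribed by the central character of $V_{\kappa(w)}$. On $V(I)[1/p]$, global reciprocity for the determinant of the first block gives the same relations, with finitely many possibilities for the scalars.
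\end{proof}

\subsection{The Galois action}\label{galois}
The tower of spaces $\widetilde{X}_{\widetilde{K}}$ is a union of connected components of the Shimura variety of the unitary similitude group \cite[Lemma 2.1.1]{CS}. These components are defined over $L^{\mathrm{ab}}$. So $\mathsf{H}=G_{L^{\mathrm{ab}}}$ acts on their cohomology, commuting with the Hecke and diamond operators.

Let $\tau$ run over a CM type of $F$, and extend each $\tau$ to an element of $G_\Q$. For a representation $\rho$ of $G_F$ and $g\in G_L$ put $\rho^\tau(g)=\rho(\tau^{-1}g\tau)$. Define
$$
V(\rho)=\bigotimes_\tau\wedge^n\rho^\tau,\qquad V'(\rho)=\bigotimes_\tau\ad^0\rho^\tau.
$$
The next lemma is a case of results of Nekov\'a\v{r} and Fayad--Nekov\'a\v{r} \cite{Nek,FN}. We recall the argument.

\begin{lemma}\label{isotypic}
Let $\rho$ be attached to an eigensystem in $H^D_!\otimes\overline{\Q}_p$, and suppose $V'(\rho)|_{\mathsf{H}}$ is irreducible. Then the eigenspace is a direct sum of copies of $V(\rho)|_{\mathsf{H}}$.
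\end{lemma}
\begin{proof}
The $\mathsf{H}$-modules $\ad^0\rho^\tau$ are irreducible and pairwise non-isomorphic. So the Lie algebra of the Zariski closure of $\mathsf{H}$ in $\prod_\tau\operatorname{PGL}_N$ is the sum of some of them. None is missing. Otherwise $\rho^\tau(\mathsf{H})$ would be irreducible with finite projective image. Its normaliser, which contains $\rho^\tau(G_L)$, would then also have finite projective image, contradicting the regularity of the Hodge--Tate weights. Hence the closure of $\mathsf{H}$ in $\prod_\tau\GL_N$ contains $\prod_\tau\SL_N$.

Our eigenspace is a subquotient of a sum of eigenspaces $W$, each with a central character, in the interior cohomology for the similitude group. The group $G_L$ acts on $W$. We use the congruence relation at primes split completely in $L$ (\cite{Wed}; see also \cite[Appendix]{Nek} and \cite{FN}). With Chebotarev's theorem, it says that each $g\in G_L$ acting on $W$ is annihilated by its characteristic polynomial on $V=V(\rho)\otimes\omega$, for a certain character $\omega$. Normalisations only affect $\omega$, because $\wedge^n\rho$ is self-dual up to twist.

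After twisting $V$ and $W$ by a power of $\epsilon$, the Zariski closure $\mathcal{H}_0$ of $G_L$ in $\GL(V)$ is the image of $\prod_\tau\GL_N$. The congruence relation holds on the closure $\mathcal{H}$ of $G_L$ in $\GL(V)\times\GL(W)$. So the kernel $\mathcal{U}$ of $\mathcal{H}\to\mathcal{H}_0$ is unipotent, and $\mathcal{H}\cong\mathcal{H}_0\ltimes\mathcal{U}$. The weights of $\mathcal{H}_0$ on $W$ are weights of $V$, and these form a single Weyl orbit. Hence $W$ is $V$-isotypic for $\mathcal{H}_0$.

If $\mathcal{U}\neq1$, its Lie algebra is a non-zero representation of the adjoint group of $\mathcal{H}_0$. So it contains some $X\neq0$ fixed by a maximal torus. For general $t$ in this torus, $t\exp(X)$ is not semisimple on $W$ but is annihilated by a separable polynomial. This is absurd, so $\mathcal{U}=1$. The lemma follows since $\omega$ is trivial on $\mathsf{H}$.
\end{proof}

\section{Boundary classes and cusp forms}\label{s6}

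\subsection{From the boundary to a cusp form}

\begin{proposition}\label{start}
There are lifts $\varrho_v$, for $v\in S$ with $v\nmid p$, for which a seed exists.
\end{proposition}
\begin{proof}
Let $l$ be a large prime. As in Lemma~\ref{twist}, there is a cyclic extension of $\Q$ of degree $l$ in which all primes below $S$ are inert, and whose conductor is a prime split in $F$. Its compositum $F_1$ with $F$ is harmless, and Lemma~\ref{twist}(2) holds over $F_1$ with $z^l$ in place of $z$. So Section~\ref{s5} applies over $F_1$. We work there, with $d_1=[F_1^+:\Q]>n^2$. Fix a complete datum $Q$.

Let $\kappa_0$ be the weight of the base change of $\pi$. It is also the weight of $r_\pi$, by \cite{AHTW}. Choose $\widetilde{K}$ so that this base change has fixed vectors under one of the levels $K$ in the boundary. It contributes to $H^*(X_K,V_{\kappa_0})[1/p]$. So the eigenvalues of $r_\pi$ occur in $H^a(\cC(K,\kappa_0))[1/p]$ for some $0\leq a<D$. Choose $e\in[1,d_1]$ with
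$$
D\leq a+en^2\leq D+n^2-1\leq D+d_1-2.
$$

For $w\mid p$, a crystalline character with trivial reduction may have as its Hodge--Tate weights any multiples of $|k(w)^\times|$. Choose such characters $\chi_w$ so that the $r_\pi|_w\otimes\chi_w$ define a separated collection with invariant $e$. Proposition~\ref{lift}, with $I^\pm=0$, gives a $Q$-representation $r'$ lifting $\rb$ which has these restrictions above $p$ and agrees with $r_\pi$ at the rest of $S$. Put
$$
\chi=(\det r'/\det r_\pi)^{1/n},\qquad r=r_\pi\otimes\chi,\qquad x=r\oplus r^*.
$$
Then $\chi$ restricts to $\chi_w$ above $p$ and is unramified at the rest of $S$. In particular $x$ is potentially diagonalisable above $p$. We form $P$ and the patched complexes with the Hodge--Tate weights of $x$.

Modulo any power of $\varpi$, the character $\chi$ is a Hecke character of level $K_1(Q_i)$ away from $p$, for almost all $i$. Multiplication by $\chi\circ\det$ therefore identifies $\cC(K,\kappa_0)$ with $\cC(K,\kappa)$, where $\kappa$ is the weight of $r$, and twists the Hecke and diamond operators by $\chi$. By Lemma~\ref{boundary}(2), the eigenvalues of $x$ occur in $H^{a+en^2}(\cC_\partial)[1/p]$.

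Complete at a maximal ideal of $\Lambda[1/p]\otimes\T$ which has these eigenvalues and lies in the support of this group. We obtain perfect complexes over a regular local ring, a completion of $\Lambda[1/p]$. Suppose the completion of $M$ is zero. Outside the support of $\cC_\partial$ we have $\cC_c\cong\cC$, so there both are concentrated in degree $D$ and equal to $M$. Hence $\cC$ is supported in codimension at least $d_1-1$, by Lemma~\ref{boundary}(3). It is a complex of free modules in degrees $\geq D$, so the acyclicity lemma gives $H^j(\cC)=0$ for $j\leq D+d_1-2$. But $H^j(\cC)\to H^j(\cC_\partial)$ is surjective for $j\geq D$. This contradicts the choice of $e$.

Thus $x$ lies on an irreducible component $Y_1$ of the support of $M$. As $M$ is torsion-free, $Y_1$ dominates $\Spec\Lambda$. So $Y_1\not\subset V(I)$, by Lemma~\ref{boundary}(3). Choose $f\in\widehat{\bigotimes}_{w\mid p}R_w$ which is non-zero at $x$ and vanishes on every component not containing $x$. The grading torus fixes $x$ and preserves each component, so we may take $f$ of degree zero. Then $fI$ does not vanish on $Y_1$, and hence does not kill $M$. So, for almost all $i$, the ideal $fI_i$ is non-zero on some eigenform in $H^D_!$. Its Galois representation $\rho_1$ is irreducible and automorphic. It is potentially unramified outside $S$. Above $p$ it lies on the same components as $x$, and so is potentially diagonalisable.

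It remains to define the $\varrho_v$. Let $v\in S$ be a place of $F^+$ not above $p$, and let $w$ be the place of $F_1^+$ above it. Lifts of $\rhob|_v$ factor through the maximal pro-$p$ extension of its splitting field. For large $l$, the Galois group of this extension is unchanged by the unramified extension of degree $l$. Indeed, the pro-$p$ part is $\Z_p$ or $\Z_p\rtimes\Z_p$, and replacing Frobenius by its $l$-th power gives the same group. So $\rho_1|_w$ extends to a lift $\varrho_v$ of $\rhob|_v$. It is generic over every finite extension, because $\rho_1|_w$ is. We may take it block diagonal, by Lemma~\ref{twist}(3).
\end{proof}

\subsection{From cusp forms to the boundary}

\begin{proposition}\label{return}
Let $x$ be as in Proposition~\ref{general}, and regard it as a prime of $\Lambda\otimes\T$. If $H^*(\cC)_x\neq0$ then $H^*(\cC_\partial)_x\neq0$.
\end{proposition}
\begin{proof}
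Suppose not. Then at $x$ we have $\cC_c\cong\cC$, and both are represented by a free module in degree $D$. So $M_x$ is a non-zero Cohen--Macaulay $P_x$-module of dimension $N|Q|$. By Proposition~\ref{general}(3), its $I$-depth is at least $dn-1\geq3$. Put $U=\Spec P_x\smallsetminus V(I)$. Then
\begin{equation}\label{depth}
H^0(U,M_x)=M_x,\qquad H^j(U,M_x)=0\quad(1\leq j\leq dn-3).
\end{equation}
The ultrapower $\mathsf{H}^*$ of $\mathsf{H}$ acts on $M_x=H^D(\cC_c)_x$.

\emph{Step 1: the monodromy is large on $U$.} Let $y\in U$, and let $\rho_y$ be the fibre of \eqref{bundle} over an algebraic closure of its residue field. For $q\in Q''$ the eigenvalues of $\Sigma_q$ are multiplicatively independent at $x$, and hence at $y$. So $\Sigma_q$ generates a Zariski dense subgroup of a maximal torus, and this torus contains $\Phi_q$.

Let $\mathcal{N}\subset\GL_N$ be generated by all $\Gamma_F$-conjugates of these tori. It is connected and has full rank. It is reductive, because it is normalised by an irreducible group. So $\mathcal{N}=\prod\GL(W_j)$ for a decomposition whose summands $W_j$ are permuted transitively by $\Gamma_F$. If there is more than one summand, then some $g\in\Gamma_F$ fixes none of them, and $\tr(\rho_y(g)\Phi_q)=0$ for all $q\in Q''$. Reducing modulo $\m_P$ gives $\tr(\rhob(g)\rhob(\Frob_{\tilde q}))=0$. This is impossible, as the $\rhob(\Frob_{\tilde q})$ span $\fl$. Thus $\mathcal{N}=\GL_N$.

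The places in $Q_i$ have degree one and distinct residue characteristics. So each inertia group above one of these characteristics lies in $G_L$, and acts non-trivially on at most one of the $\rho_y^\tau$. It follows that $\Gamma_L$ is Zariski dense in $\prod_\tau\GL_N$. Taking commutators, the closure of $\mathsf{H}^*$ contains $\prod_\tau\SL_N$. In particular $V(\rho_y)$ and $V'(\rho_y)$ are irreducible under $\mathsf{H}^*$.

\emph{Step 2: the sheaf $M_x|_U$ is a sum of consecutive twists.} Put $\cV=V(\mathcal{W})$, a vector bundle on $U$. Let $t\colon\mathsf{H}^*\to P$ be its trace. By Step 1, given $y\in U$ there are $g_1,\dots,g_r\in\mathsf{H}^*$ forming a basis of $\operatorname{End}V(\rho_y)$. So $\delta=\det(t(g_ag_b))$ does not vanish at $y$. Define $\delta'$ in the same way using $V'$. For $g\in\mathsf{H}^*$, let $(c_a(g))_a$ be the product of the adjugate of $(t(g_ag_b))$ with the vector $(t(gg_b))_b$. Consider
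$$
\xi=\delta\delta'\Big(\delta g-\sum_ac_a(g)g_a\Big).
$$
The same formula defines an operator at each level $i$. On an eigenspace in $H^D_!$, either $\delta\delta'=0$, or Lemma~\ref{isotypic} applies and the bracket vanishes by Cramer's rule. So $\xi$ kills $M_x$.

Hence the action of $\cO_U[\mathsf{H}^*]$ on $M_x|_U$ factors through its quotient $\mathcal{E}nd(\cV)$. By Morita equivalence $M_x|_U\cong\cL\otimes\cV$ for a coherent sheaf $\cL$ on $U$. By \eqref{bundle}, $\cV$ is a direct sum of line bundles $(B^+)^{\otimes j}$, and every $j$ with $0\leq j\leq dn$ occurs. Put
$$
\cL_j=\cL\otimes(B^+)^{\otimes j},\qquad M_j=H^0(U,\cL_j).
$$
By \eqref{depth}, for $0\leq j\leq dn$ the module $M_j$ is finite over $P_x$, and $H^a(U,\cL_j)=0$ for $1\leq a\leq dn-3$.

\emph{Step 3: there are too many twists.} Write $s=s^+$. The line bundle $B^+$ is generated on $U$ by $s$ global sections. Their Koszul complex gives an exact sequence
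$$
0\to\cL_0\to\cL_1^{\oplus s}\to\cdots\to\cL_{s-2}^{\oplus\binom{s}{2}}\to\cL_{s-1}^{\oplus s}\to\cL_s\to0.
$$
The last map is surjective on global sections provided $H^a(U,\cL_{s-1-a})=0$ for $1\leq a\leq s-1$. This holds because $s-1=dn-s^--1\leq dn-3$. Therefore $M_s=B^+M_{s-1}$.

In the same way, the $s^-$ generators of $B^-=(B^+)^{-1}$ give a resolution of $\cL_{s-1}$ by sums of copies of $\cL_s,\dots,\cL_{s-1+s^-}$. Here $s-1+s^-=dn-1$ and $s^--1\leq dn-3$. Therefore $M_{s-1}=B^-M_s$.

Together these give $M_s=IM_s$. Since $x\in V(I)$, Nakayama's lemma gives $M_s=0$. As $U$ is quasi-affine it follows that $\cL=0$, and then $M_x=0$ by \eqref{depth}. This is a contradiction.
\end{proof}

\section{Change of weight}\label{s7}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Twist as in Lemma~\ref{twist}. Proposition~\ref{start} gives lifts $\varrho_v$ for $v\in S$, $v\nmid p$, and a seed $\rho_1$ over a harmless field $F_1$.

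Twist the given lifts of weight $\lambda$ by crystalline characters with trivial reduction, whose weights are multiples of the $|k(v)^\times|$, so as to obtain a separated collection with $e=\lfloor d/2\rfloor$. Let $\kappa$ be the resulting weight. Then $V_\kappa/\varpi\cong V_\lambda/\varpi$, so it suffices to show that $\rb$ is automorphic of weight $\kappa$. If $d$ is even then $s^\pm=dn/2\geq2$. If $d$ is odd then $s^+>s^-=n(d-n)/2\geq2$. So we have a balanced local datum $(\varrho_v)_{v\in S}$ over $F$ which is potentially diagonalisable above $p$.

The weights of $\rho_1|_w\otimes\varrho_v|_w$ need not be regular, so we pass through a third weight. Choose a harmless $F_3\supset F_1$, with $[F_3^+:\Q]$ even, over which $\rhob$ is trivial above $p$. Over $F_3$ choose a balanced local datum which above $p$ consists of sums of crystalline characters. We take the gaps between their Hodge--Tate weights larger than all differences between weights of $\rho_1$, and larger than all differences between weights of the $\varrho_v$. Proposition~\ref{transfer}, applied to the seed $\rho_1|_{F_3}$, gives a seed $\rho_3$ over $F_3$ with these widely spaced weights.

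Now apply Proposition~\ref{transfer} over $F$, to $(\varrho_v)$ and the seed $\rho_3$. We obtain a complete datum $Q$, a point $x$ as in Proposition~\ref{general}, and a component $Y$ through $x$. A Zariski dense set of points $y\in Y$ are limits of automorphic representations $\rho_i$.

The cuspidal representation belonging to $\rho_i$ is regular algebraic and conjugate self-dual. It is therefore the base change of a cuspidal representation of $\widetilde{G}$ which is discrete series at infinity, compatibly at all places. This is \cite[Theorem 2.5.2 and Corollary 2.5.5]{Mok}; the generic descent of \cite{GRS}, together with \cite{KK}, may be used instead. The descent can be taken unramified above $p$ and outside $S\cup Q_i$. For $v\in S$, $v\nmid p$, the lift $\rho_i|_v$ is block diagonal up to conjugation and has bounded conductor. So the descent lies in one of finitely many Bernstein components at $v$. We can thus fix $\widetilde{K}$ such that every $\rho_i$ contributes to $H^D$ at level $\widetilde{K}_1(Q_i)$.

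Fix $y$, lying over the character $\chi$. Each $\rho_i$ gives a primitive eigenvector in the bottom term of the minimal complex specialised at $\chi$. These terms have bounded rank, so the limit is a non-zero eigenvector in $H^D(\cC\otimes_{S_\infty}\chi)$. Hence $y$ lies in the support of $H^*(\cC)$. The support is closed, so it contains $Y$, and in particular $x$.

By Proposition~\ref{return}, $H^*(\cC_\partial)_x\neq0$. By Lemma~\ref{boundary}(1), $\rb$ is automorphic of weight $\kappa$, and hence of weight $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
In cases (1) and (4) every crystalline lift is potentially diagonalisable, by \cite{GL} and \cite{BLL} respectively. In case (2) there is a potentially diagonalisable lift of the same weight, by the first main theorem of \cite{Bar}. In case (3), \cite{GLS} provides one whose weight is attached to the same Serre weight, and so gives the same local system modulo $\varpi$. Now apply Theorem~\ref{thmA}.
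\end{proof}

\begin{thebibliography}{BLGGT}

\bibitem[AHTW]{AHTW} L. A'Campo, B. Hevesi, J. Thorne and D. Whitmore, \emph{Local-global compatibility of automorphic Galois representations over CM fields at $p$}, arXiv:2607.11763.

\bibitem[ACC+]{ACC} P. Allen, F. Calegari, A. Caraiani, T. Gee, D. Helm, B. Le Hung, J. Newton, P. Scholze, R. Taylor and J. Thorne, \emph{Potential automorphy over CM fields}, Ann. of Math. 197 (2023).

\bibitem[ANT]{ANT} P. Allen, J. Newton and J. Thorne, \emph{Automorphy lifting for residually reducible $l$-adic Galois representations, II}, Compos. Math. 156 (2020).

\bibitem[AC]{AC} J. Arthur and L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. 120 (1989).

\bibitem[BLGG]{BLGG} T. Barnet-Lamb, T. Gee and D. Geraghty, \emph{Serre weights for $U(n)$}, J. Reine Angew. Math. 735 (2018).

\bibitem[BLGGT]{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).

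\bibitem[Bar]{Bar} R. Bartlett, \emph{Potentially diagonalisable lifts with controlled Hodge--Tate weights}, arXiv:1812.02042.

\bibitem[BLL]{BLL} R. Bartlett, B. Le Hung and B. Levin, \emph{Resolutions of spaces of crystalline representations and modularity}, with an appendix by A. Dotto, arXiv:2604.17466.

\bibitem[BC09]{BC09} J. Bella\"iche and G. Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).

\bibitem[BC11]{BC11} J. Bella\"iche and G. Chenevier, \emph{The sign of Galois representations attached to automorphic forms for unitary groups}, Compos. Math. 147 (2011).

\bibitem[BG]{BG} R. Bellovin and T. Gee, \emph{$G$-valued local deformation rings and global lifts}, Algebra Number Theory 13 (2019).

\bibitem[CG]{CG} F. Calegari and D. Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).

\bibitem[Car]{Car} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).

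\bibitem[CN]{CN} A. Caraiani and J. Newton, \emph{On the modularity of elliptic curves over imaginary quadratic fields}, arXiv:2301.10509.

\bibitem[CS]{CS} A. Caraiani and P. Scholze, \emph{On the generic part of the cohomology of non-compact unitary Shimura varieties}, Ann. of Math. 199 (2024).

\bibitem[CHT]{CHT} L. Clozel, M. Harris and R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).

\bibitem[Con]{Con} B. Conrad, \emph{Irreducible components of rigid spaces}, Ann. Inst. Fourier 49 (1999).

\bibitem[DT]{DT} A. Dotto and J. Thorne, \emph{On the modularity of residually reducible Galois representations of rank 2}, arXiv:2610.41764.

\bibitem[FN]{FN} K. Fayad and J. Nekov\'a\v{r}, \emph{Semisimplicity of certain Galois representations occurring in \'etale cohomology of unitary Shimura varieties}, Amer. J. Math. 141 (2019).

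\bibitem[GL]{GL} H. Gao and T. Liu, \emph{A note on potential diagonalizability of crystalline representations}, Math. Ann. 360 (2014).

\bibitem[GHS]{GHS} T. Gee, F. Herzig and D. Savitt, \emph{General Serre weight conjectures}, J. Eur. Math. Soc. 20 (2018).

\bibitem[GLS]{GLS} T. Gee, T. Liu and D. Savitt, \emph{The weight part of Serre's conjecture for $\GL(2)$}, Forum Math. Pi 3 (2015).

\bibitem[GRS]{GRS} D. Ginzburg, S. Rallis and D. Soudry, \emph{The descent map from automorphic representations of $\GL(n)$ to classical groups}, World Scientific (2011).

\bibitem[Har]{Har} M. Harris, \emph{Potential automorphy of odd-dimensional symmetric powers of elliptic curves and applications}, in Algebra, arithmetic, and geometry II, Progr. Math. 270 (2009).

\bibitem[KW]{KW} C. Khare and J.-P. Wintenberger, \emph{Serre's modularity conjecture (II)}, Invent. Math. 178 (2009).

\bibitem[KK]{KK} H. Kim and M. Krishnamurthy, \emph{Stable base change lift from unitary groups to $\GL_n$}, Int. Math. Res. Pap. (2005).

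\bibitem[Kis]{Kis} M. Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).

\bibitem[Lab]{Lab} J.-P. Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in On the stabilization of the trace formula, International Press (2011).

\bibitem[LL]{LL} D. Le and B. Le Hung, \emph{The weight part of Serre's conjecture over CM fields}, arXiv:2501.02382.

\bibitem[Mok]{Mok} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).

\bibitem[Nek]{Nek} J. Nekov\'a\v{r}, \emph{Eichler--Shimura relations and semisimplicity of \'etale cohomology of quaternionic Shimura varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem[NT]{NT} J. Newton and J. Thorne, \emph{Torsion Galois representations over CM fields and Hecke algebras in the derived category}, Forum Math. Sigma 4 (2016).

\bibitem[Sch15]{Sch15} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).

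\bibitem[Sch18]{Sch18} P. Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem[SW]{SW} C. Skinner and A. Wiles, \emph{Residually reducible representations and modular forms}, Publ. Math. IH\'ES 89 (1999).

\bibitem[Sta]{Sta} R. Stanley, \emph{Linear Diophantine equations and local cohomology}, Invent. Math. 68 (1982).

\bibitem[Swe]{Swe} N. Sweeting, \emph{Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory}, arXiv:2012.11771.

\bibitem[Wed]{Wed} T. Wedhorn, \emph{Congruence relations on some Shimura varieties}, J. Reine Angew. Math. 524 (2000).

\end{thebibliography}
\end{document}
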